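# Bordered Heegaard Floer homology is a (2+1+1)-dimensional field theory: a combinatorial proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhan proved combinatorially that $\widehat{HF}$ of a closed 3-manifold, and the weight-zero bimodule of a mapping class, are well defined up to isomorphism. We extend this to a pseudofunctor on the bicategory of connected surfaces, 3-dimensional cobordisms and 4-dimensional cobordisms with corners, in every weight. We also show that the extension is unique. The construction uses no holomorphic curves and no computer calculation.

## 1. Introduction

We work over $\mathbb F=\mathbb Z/2$.

### Previous results

Ozsváth–Stipsicz–Szabó [OSS] and Zhan [Z1] proved combinatorially that the *isomorphism class* of $\widehat{HF}(Y)$ is an invariant. Zhan did the same for the weight-zero bimodules of mapping classes. His proof for 3-manifolds ends with a computer calculation. Neither paper produces canonical isomorphisms or cobordism maps.

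With holomorphic curves, more is known.

* For closed 3-manifolds, $\widehat{HF}$ is natural [JTZ] and has cobordism maps [OS]. There are combinatorial methods for computing with these maps [LMW, Co], but their invariance rests on analysis.
* Lipshitz–Ozsváth–Thurston constructed the bordered bimodules up to homotopy equivalence, with pairing theorems and a mapping class group action [LOT1, LOT2]. Hendricks–Lipshitz [HL] showed that the modules of handlebodies are rigid. Guth–Kang [GuK] proved naturality of the type A and type D modules.
* Lipshitz–Ozsváth–Thurston expected 4-manifolds with corners to induce maps of bimodules satisfying gluing axioms [LOT4, Remark 5]. Brown [Br] carried this out for Lefschetz fibrations between mapping cylinders, and maps for some other particular cobordisms appear in [GuK].

To my knowledge the last problem has remained open in general, by any method. We solve it.

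### The result

Let $\mathrm{Cob}$ be the following bicategory.

* An object is a pointed matched circle $Z$, possibly of genus zero. It represents a surface $F(Z)$ with one boundary circle.
* A 1-morphism $Y:Z_0\to Z_1$ is a connected oriented cobordism from $F(Z_0)$ to $F(Z_1)$ with side $S^1\times I$. Equivalently, it is a strongly bordered 3-manifold. The outgoing end is the type D side.
* A 2-morphism $W:Y\to Y'$ is a compact connected oriented smooth 4-manifold with $\partial W=-Y\cup(\partial Y\times I)\cup Y'$, up to diffeomorphism rel boundary.

The target bicategory consists of differential algebras, bimodules with the derived tensor product, and morphisms in the derived category.

**Theorem.** For every $w\in\mathbb Z$ there is a pseudofunctor $M$ on $\mathrm{Cob}$ sending $Z$ to the strands algebra $A(Z,w)$. More precisely:

1. Each $Y$ has a graded bimodule $M(Y)$, defined up to canonical isomorphism. Diffeomorphisms rel boundary induce isomorphisms functorially, and isotopic diffeomorphisms induce the same one.
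2. There are natural, associative and unital isomorphisms $M(Y_2)\otimes^L M(Y_1)\to M(Y_2\circ Y_1)$.
3. Each $W:Y\to Y'$ induces a morphism $M(W):M(Y)\to M(Y')$. Stacking cobordisms corresponds to composition. Gluing them along $F(Z)\times I$ corresponds to the tensor product.
4. $M$ is the unique pseudofunctor that has the standard values on arcslides and single 3-dimensional handles and respects gradings, in the sense of §8.
5. $M(Y)$ is isomorphic to the weight-$w$ part of $\widehat{CFDA}(Y)$.

Parts 1–4 are proved without holomorphic curves.

Taking $w=0$ and both surfaces to be discs gives a combinatorial construction of $\widehat{HF}$ as a functor on closed 3-manifolds with a framed basepoint and cobordisms with a framed arc. I do not prove that this functor is naturally isomorphic to the one defined by holomorphic triangles. Part 5 compares only the objects.

Three ideas are borrowed. Building field theories by Cerf theory is the method of Wehrheim and Woodward (see [We]). Graded rigidity is used in [LOT2, LOT3, Z1, HL]. Defining handle maps by classes of top degree follows [OS]. The main new step is §6, where rigidity and a triangulation give naturality and coherent gluing at once.

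## 2. Conventions and quoted results

### Algebras and gradings

Let $Z$ have genus $g$. We regard its $2g$ matched pairs as arcs, the cores of the handles, cutting $F(Z)$ into a disc. The algebra $A=A(Z,w)$ has an idempotent $e_s$ for each set $s$ of $g+w$ pairs. It is zero if $|w|>g$. Put $E_s=Ae_s$.

A strand diagram $\alpha$ has a multiplicity $[\alpha]$ and a degree $\operatorname{gr}\alpha=(\iota(\alpha),[\alpha])\in G'(Z)$, where $\iota=\mathrm{inv}-m$ [Z1, §2.2]. Each moving strand contributes $-\frac12$ to $\iota$, and each pair of moving strands contributes at most $0$. So with $n$ moving strands,
$$\iota(\alpha)\le -n/2,\quad\text{with equality if } n\le1. \tag{1}$$
A *short chord* is a diagram with one moving strand, of length one. We take $G'(Z)$ to be the usual index-two subgroup, so its elements of multiplicity zero are the powers of the central element $\lambda$.

To avoid choosing refinement data we use the groupoid $\mathcal G(Z,w)$. Its objects are the sets $s$. Its arrows $s\to t$ are the elements of $G'(Z)$ whose multiplicity has boundary $t-s$ once matched points are identified. Its vertex groups are the refined group $G(Z)$, a central extension of $H_1(F(Z))$ by $\langle\lambda\rangle$.

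**Lemma 1.** If $|w|<g$, then $\lambda$ and the degrees of short chords generate $\mathcal G(Z,w)$.

*Proof.* Consider the graph whose vertices are the pairs and whose edges are the intervals of $Z$. It is connected, and it has no loops because adjacent points are never matched. A short chord or its inverse moves a token along an edge to an empty vertex. Moves in a spanning tree connect all the sets $s$, and every edge can be used by some $s$. So we can realize any endpoints together with any multiplicities off the tree. These data determine an arrow up to a power of $\lambda$. ∎

A *graded bimodule* is graded by a set with commuting actions of the two groupoids, on which the two elements $\lambda$ agree. We discard any orbit of this set whose summand is acyclic. The set is *principal* if each action is free and transitive. A *graded isomorphism* is an equivariant bijection of grading sets together with a degree-preserving isomorphism in the derived category.

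We write $\cong$ for graded isomorphism and $\simeq$ for ungraded isomorphism. We view bimodules as functors on left modules and write their composition by juxtaposition. The symbol $\otimes$ is over $\mathbb F$, and $\operatorname{Hom}$ means all morphisms in the derived category.

### Quoted results

The first four are combinatorial and the fifth is topological.

**(Q1) The identity** ([LOT3, §3], [Z1, §2.4], [Z2]). The type DD bimodule $DD_Z$ over $A(Z,w)$ and $A(-Z,-w)$ has generators $x_s$. Its differential is $\delta x_s=\sum\xi\otimes\bar\xi\otimes x_t$, summed over all chords $\xi$ from a pair in $s$ to a pair not in $s$. Its grading set is principal. A term $\alpha\otimes\bar\beta\otimes x_t$ has degree $\lambda^n\operatorname{gr}x_s$ exactly when $[\alpha]=[\beta]$ and $n=\iota(\alpha)+\iota(\beta)$.

The bimodule $DD_Z$ is invertible. This holds in all weights, because the Koszul complex in weight $w$ is a direct summand of the weight-zero Koszul complex of some $Z_0\#Z$.

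**(Q2) Arcslides** ([LOT3], [Z1, §§2.5, 4.1]). Let $\tau:Z\to Z'$ slide an end of the pair $B$ over the pair $C$. It has an explicit type DD bimodule, whose formula and grading make sense in every weight. Write this bimodule as $\Phi_\tau DD_Z$, where $\Phi_\tau$ is an $A(Z',w)$–$A(Z,w)$ bimodule. The grading set of $\Phi_\tau$ is principal and induces $\tau_*$ on $H_1$.

The type D structure $\Phi_\tau E_s$ equals $E_s$ unless $B\in s$ and $C\notin s$. In that case it has two generators, in idempotents $s$ and $s-B+C$. They are joined by the short chord between the moved point and the adjacent end of $C$.

**(Q3) Locality** (read off from the same formulas; compare [Z1, §2.5]). Let $\tilde\tau$ be $\tau$ performed in $Z_0\#Z$ or $Z\#Z_0$. Each term of its DD bimodule has equal multiplicities on the two copies of the connecting interval. The terms where this multiplicity is zero form the graded external tensor product of $DD_{Z_0}$ with the DD bimodule of $\tau$, summed over the ways of splitting the weight. The same holds with the identity in place of $\tau$.

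**(Q4) Zhan's theorem** ([Z1, Theorem 2]). In weight zero, if $\tau_n\cdots\tau_1$ is the identity mapping class, then $\Phi_{\tau_n}\cdots\Phi_{\tau_1}\simeq\mathrm{Id}$. This part of [Z1] does not use a computer.

**(Q5) Connected Cerf theory** ([Ju, Theorems 1.7–1.8], [GaK, Theorems 1.3–1.4 and §4]). For $n=2,3$, connected cobordisms between connected $n$-manifolds are generated by diffeomorphisms and by surgeries on framed spheres of dimension less than $n$ with connected result. The relations are:

* (R1) diffeomorphisms compose, and isotopic ones agree;
* (R2) surgery is natural under diffeomorphisms;
* (R3) disjoint surgeries commute, when all four manifolds are connected;
* (R4) if the second attaching sphere meets the first belt sphere once transversely, the composite is the cancellation diffeomorphism;
* (R5) reflecting both factors of a framed sphere has no effect.

We use this for manifolds with a fixed boundary, along which cobordisms are products. The proof is unchanged, since it takes place away from that boundary.

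### First consequences

By (Q1), the diagonal bimodule has a finite Koszul resolution graded by length. Tensoring with it and filtering by length shows that every finite type D structure is homotopy equivalent to a bounded one. So finite type D, DA and DD models compute derived Hom and tensor products, and we pass freely among them. Cancellation gives reduced models, which for type D structures are unique up to isomorphism.

The algebra $A(Z_0,w_0)\otimes A(Z,w)$ is a corner $eA(Z_0\#Z,w_0+w)e$, and it is also a quotient of that algebra. Write $i_*$ and $q_*$ for induction along the inclusion and the quotient map. Then $i_*$ is fully faithful and $q_*i_*=\mathrm{Id}$. If the corner is nonzero, its grading groupoid is a full subgroupoid of the large one, and hence equivalent to it.

**Lemma 2.** We have $\Phi_{\tilde\tau}i_*\cong i_*(\mathrm{Id}\otimes\Phi_\tau)$. Moreover (Q4) holds in every weight. In particular, each $\Phi_\tau$ is invertible.

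*Proof.* By (Q3), $q_*\Phi_{\tilde\tau}$ and $(\mathrm{Id}\otimes\Phi_\tau)q_*$ agree after composing with the invertible bimodule $DD_{Z_0\#Z}$. So they agree. By (Q2), all generators of $\Phi_{\tilde\tau}i_*$ have idempotents in the corner. Hence
$$\Phi_{\tilde\tau}i_*\cong i_*q_*\Phi_{\tilde\tau}i_*\cong i_*(\mathrm{Id}\otimes\Phi_\tau).$$

Let $\Phi$ be a product of arcslide bimodules representing the identity mapping class. Take $w_0=-w$ and $Z_0$ of genus at least $|w|$. Then (Q4) and $q_*i_*=\mathrm{Id}$ give $\mathrm{Id}\otimes\Phi\simeq\mathrm{Id}\otimes\mathrm{Id}$. Tensoring the first factor with a projective module on one side and the corresponding simple module on the other gives $\Phi\simeq\mathrm{Id}$. ∎

## 3. Handle bimodules

Let $T$ be the genus-one circle, with points $a_1<b_1<a_2<b_2$. Over $A(T,0)$, let $L$ and $L'$ be the type D structures with one generator and differentials $\rho=\rho_{12}$ and $\rho_{23}$, respectively. They are graded by the cosets of $\langle\lambda\operatorname{gr}\rho_{12}\rangle$ and $\langle\lambda\operatorname{gr}\rho_{23}\rangle$. Direct calculation gives
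$$\operatorname{End}(L)=\Lambda:=\mathbb F[\rho]/\rho^2,\qquad \operatorname{Hom}(L,L')=\mathbb F\theta,\qquad \operatorname{Hom}(L',L)=\mathbb F\theta',\qquad \theta'\circ\theta=\rho. \tag{2}$$
Here $\theta=\rho_1+\rho_3$ and $\theta'=\rho_2$. Each of these spaces lies in one free $\lambda$-orbit of degrees, and $\rho\in\Lambda$ has degree $-1$.

For $K\in\{L,L'\}$ define
$$P^r_KX=i_*(X\otimes K)\ \text{ over }Z\#T,\qquad P^\ell_KX=i_*(K\otimes X)\ \text{ over }T\#Z.$$
Let $N^r_K$ and $N^\ell_K$ be the right adjoints, graded by the opposite sets. They restrict to the corner and apply $R\mathrm{Hom}(K,-)$. We omit the subscript when $K=L$.

**Lemma 3.**

(a) On either side, $N_KP_{K'}\cong\mathrm{Id}\otimes\operatorname{Hom}(K,K')$. In particular, $PX\cong PX'$ implies $X\cong X'$.

(b) The functors $P_K$ and $N_K$ commute with the arcslides of $Z$.

(c) $P^\ell P^r_K\cong P^r_KP^\ell$ and $N^\ell P^r_K\cong P^r_KN^\ell$, naturally in $K$. Also $N^\ell N^r\cong N^rN^\ell$.

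*Proof.* Part (a) holds because $i_*$ is fully faithful. To cancel $P$, apply $N_{L'}$. Part (b) is Lemma 2 and its adjoint. The first formula in (c) is associativity of induction, and the last is its adjoint.

For the mixed formula, consider the natural surjection $P^r_KX\to X\otimes K$, where $A(Z\#T,w)$ acts on the target through $q$. For $X=E_s$, its kernel is spanned by diagrams with exactly one strand meeting $T$. That strand enters from $Z$ and ends at one of the two points of the pair occupied by $K$. The differential of $K$ maps diagrams with the lower endpoint bijectively to those with the upper endpoint. So the kernel is acyclic, and $P^r_K$ is simply $X\mapsto X\otimes K$.

In this form it visibly commutes with restriction to the left corner and with $R\mathrm{Hom}(L,-)$. The grading sets of both composites are the product, over $\lambda$, of $\mathcal G(Z,w)$, the set of $K$ and the opposite set of $L$. ∎

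### Moving a handle

A *handled circle over $Z$* is obtained from $Z$ by inserting three consecutive points $a_1<b_1<a_2$, called the *cluster*, and one more point $b_2$ outside the cluster. Examples are $Z\#T$ and $T\#Z$.

The arc $a$ and the interval $[a_1,a_2]$ form a curve $c$. Compressing along $c$ gives $F(Z)$ with two marked points, the *feet*. The halves of the arc $b$ join the feet to $b_1$ and $b_2$. We use three moves.

* (m1) Slide a point over $a$. This carries the cluster past that point. If the point is $b_1$, it is the Dehn twist about $c$.
* (m2) Slide $b_2$ over a pair of $Z$.
* (m3) Slide $a_1$ and then $a_2$ over $b$. This transfers the cluster to the other end of $b$.

Each move preserves $c$ and induces the identity on $F(Z)$. Let $\mathcal K$ be the group of mapping classes of $F(Z\#T)$ with these two properties.

**Lemma 4.** Every element of $\mathcal K$ is a product of moves. There is also a product of moves from $Z\#T$ to $T\#Z$.

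*Proof.* By the Birman exact sequence [FM], $\mathcal K$ is generated by the twist about $c$, a half twist exchanging the feet, and pushes of one foot around generators of $\pi_1F(Z)$. The first is (m1). The second is (m1) for the point $b_2$, followed by (m3).

By (m3), either foot can be made the cluster or the single point. As the cluster, it can cross any arc of $Z$ near an endpoint. As the single point, it can travel alongside any arc. Keeping the other foot at the end of the circle, we obtain pushes around generators of $\pi_1F(Z)$. The same moves carry both feet to the start of the circle. ∎

For an idempotent $s$ of $Z$ and any handled circle, let $O_s$ be the type D structure with one generator, in idempotent $s\cup a$, and with differential the chord $\rho=[a_1,a_2]$. It is graded by the cosets of $\gamma=\lambda\operatorname{gr}\rho$, whose multiplicity is $[c]$. For $Z\#T$ and $T\#Z$ we have $O_s=PE_s$.

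**Lemma 5.** Each move takes $O_s$ to $O_s$, up to $\simeq$.

*Proof.* The only diagrams from $s\cup a$ to itself with multiplicity in $\mathbb Z[c]$ are the idempotent and $\rho$. This has two consequences.

First, $O_s\not\simeq E_{s\cup a}$. An isomorphism would be a unit $u$ with $du=\rho u$, but $\rho$ cannot occur in $du$.

Second:

> $(*)$ Suppose a graded type D structure has one generator, in idempotent $s\cup a$, and the stabilizer of its degree maps isomorphically onto $\mathbb Z[c]$. Then its differential is $0$ or $\rho$.

For (m1) and (m2), (Q2) gives $\Phi E_{s\cup a}=E_{s\cup a}$, and $(*)$ applies to $\Phi O_s$. The differential cannot be zero, because $\Phi$ is invertible and $O_s\not\simeq E_{s\cup a}$.

For (m3), consider the circle reached after the first slide. It has two short chords $\sigma_1,\sigma_2$ from $b$ to $a$, one at each end of $b$, and $[c]=\pm([\sigma_1]-[\sigma_2])$. By (Q2), $\Phi E_{s\cup a}$ is the cone of one of them, say $\sigma_1$.

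The structure $\Phi O_s$ has the same two generators. The term $\sigma_1$ survives in it, since each input $\rho$ changes the output multiplicity by the same nonzero class $\pm[c]$. By the grading, every term has multiplicity congruent modulo $[c]$ to $[\sigma_1]$, $-[\sigma_1]$ or $0$, according to its endpoints. Multiplicities are nonnegative and $\lambda$ acts freely, so the only other possible term is $\sigma_2$. It must occur, since $\Phi O_s\not\simeq\Phi E_{s\cup a}$.

Thus $\Phi O_s=\operatorname{Cone}(\sigma_1+\sigma_2)$. The inverse of the second slide is a slide of the same kind as the first, so it also takes $O_s$ to this cone. ∎

### From objects to bimodules

Call $Z$ *large* if $g\ge2$ and $g>|w|$.

**Lemma 6.** Let $Z$ be large, and let $Q$ be $P^r$ or $P^\ell$. Let $\Phi$ be a product of arcslide bimodules from $Z\#T$ to the target circle of $Q$. Suppose that the underlying mapping class sends $[c]$ to $\pm[c]$ and fixes $H_1(F(Z))$ modulo $[c]$. If $\Phi P^rE_s\simeq QE_s$ for every $s$, then $\Phi P^r\cong Q$.

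*Proof.* A reduced graded DA model of $\Psi=\Phi P^r$ has one generator $y_s$ for each $s$, with left idempotent $s\cup a$. By $(*)$, $\delta^1_1y_s=\rho\otimes y_s$, and the stabilizer of $\operatorname{gr}y_s$ is $\langle\gamma\rangle$. All outputs lie in the corner algebra $A\otimes\Lambda$, where $A=A(Z,w)$.

*Step 1: short chords.* For an arrow $u:s\to t$ of $\mathcal G(Z,w)$, write $\operatorname{gr}y_s\cdot u=f(u)\cdot\operatorname{gr}y_t$. The difference $[f(u)]-[u]$ is well defined modulo $[c]$ and additive in $u$. By hypothesis it vanishes on loops, so it depends only on $s$ and $t$.

The isomorphism induced by $\Phi$ on
$$\operatorname{Hom}(O_s,O_t)=H(e_sAe_t)\otimes\Lambda$$
translates multiplicities modulo $[c]$ by this difference. Suppose a short chord $\xi$ joins $s$ to $t$. Then the multiplicities that occur form a finite nonempty subset of a torsion-free group, so the translation is zero. For $s=t$ it is also zero.

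Hence $\Phi$ restricts to a ring automorphism of $\Lambda\subset\operatorname{End}(O_s)$, necessarily the identity. It also restricts to a $\Lambda$-linear automorphism of $\Lambda\xi$. Therefore $\delta^1_2(y_s,\xi)$ contains $\xi\otimes y_t$.

By Lemma 1, it follows that $\operatorname{gr}y_s\cdot u=u\cdot\operatorname{gr}y_t$ for all $u$. So the grading sets of $\Psi$ and $Q$ are isomorphic, by a bijection matching the degrees of the generators.

*Step 2: possible terms.* Write the differential of $\Psi DD_Z$ as $\delta'+\rho\delta''$. By Step 1 and (Q1), each of its terms $\rho^j\alpha\otimes\bar\beta$ satisfies $[\alpha]=[\beta]$ and $\iota(\alpha)+\iota(\beta)=j-1$.

By (1), $\delta''$ consists of idempotents, so $\delta''=1$. Also by (1), $\delta'$ is a sum of some of the terms of $DD_Z$. It includes all the short chords and satisfies the structure equation.

*Step 3: all terms occur.* This follows the argument of [LOT3, §3]. Let $k_{pr}$ be the coefficient in $\delta'$ of the chord $[p,r]$, in a given idempotent. Suppose $p<q<r$ lie in three distinct pairs. Consider the element that is the single strand $[p,r]$ on one side and is broken at $q$ on the other. Its coefficient in the structure equation gives
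$$k_{pr}=k_{pq}k_{qr}. \tag{3}$$
The two factors are taken in the idempotents in which they compose. The chord $[p,q]$ comes first if the pair of $q$ is unoccupied, and second otherwise.

We induct on length. Equation (3) handles every chord except those whose interior points are all matched to its endpoints. Since adjacent points are not matched, such a chord, if not short, spans four consecutive points $1,2,3,4$ with $1\sim3$ and $2\sim4$.

As $g\ge2$, there is a neighbouring point, which by symmetry we call $5$. Three uses of (3) give $k_{15}=k_{12}k_{23}k_{34}k_{45}=1$. Then $k_{15}=k_{14}k_{45}$ gives $k_{14}=1$. Every idempotent for $[1,4]$ arises here, in one order or the other.

Thus $\Psi DD_Z\cong Q\,DD_Z$, and we cancel $DD_Z$. ∎

## 4. Invariance up to graded isomorphism

Let $\mathbf p:Z\to Z\#T$ be the standard 1-handle cobordism with meridian $c$, and let $\mathbf n$ be its reverse. Let $\mathbf p'$ be the 1-handle cobordism whose meridian is the curve given by the pair $b$. Let $\mathbf p^\ell$ and $\mathbf n^\ell$ be the left-hand versions of $\mathbf p$ and $\mathbf n$.

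**Proposition 7.** There is a functor from diffeomorphism classes of 1-morphisms to graded isomorphism classes of bimodules with
$$\tau\mapsto\Phi_\tau,\quad \mathbf p\mapsto P^r,\quad \mathbf n\mapsto N^r,\quad \mathbf p'\mapsto P^r_{L'},\quad \mathbf p^\ell\mapsto P^\ell,\quad \mathbf n^\ell\mapsto N^\ell.$$

*Proof.* Every cobordism is a word in arcslides, $\mathbf p$ and $\mathbf n$. We use the first three formulas as the definition. By (Q5) with $n=2$, it suffices to check:

* (a) the relations among arcslides;
* (b) that $\mathbf p$ and $\mathbf n$ commute with the arcslides of $Z$;
* (c) that $\varphi\mathbf p=\mathbf p$ and $\mathbf n\varphi=\mathbf n$ for $\varphi\in\mathcal K$;
* (d) cancellation of handles;
* (e) commutation of disjoint handles.

Indeed, (a)–(c) give each single handle attachment a well-defined value, compatible with reparametrizing its ends. After a change of coordinates, each case of (d) and (e) then needs checking in only one model.

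First assume that all circles involved are large. Relation (b) is Lemma 3(b). Relation (c) follows from Lemmas 4, 5 and 6, and by taking adjoints.

For (a), let $\Phi$ represent the identity mapping class. By Lemma 2, $\tilde\Phi P^r\cong P^r\Phi$ satisfies the hypotheses of Lemma 6. So $P^r\Phi\cong P^r$, and Lemma 3(a) gives $\Phi\cong\mathrm{Id}$.

Sliding $b_2$ over $a$ inside $T$ changes $\mathbf p$ to $\mathbf p'$. By the proof of Lemma 5 it takes $L$ to $L'$, with its grading. So $\mathbf p'\mapsto P^r_{L'}$ by Lemma 2, in any genus. Now (d) is the isomorphism $N^rP^r_{L'}\cong\mathrm{Id}$.

Lemmas 4–6 also give $\mathbf p^\ell\mapsto P^\ell$, and hence $\mathbf n^\ell\mapsto N^\ell$. In (e), the surface of highest genus carries two disjoint curves with connected complement. So we may take the four circles to be $Z$, $T\#Z$, $Z\#T$ and $T\#Z\#T$. The three possible relations are then Lemma 3(c).

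Now drop the assumption of largeness. If $V$ is a word in $\Phi_\tau$, $P^r$ and $N^r$, let $\tilde V$ be the same word with $T$ added on the left of every circle. By Lemma 3,
$$N^\ell\,\tilde V\,P^\ell_{L'}\cong V\,N^\ell P^\ell_{L'}\cong V.$$
So each relation follows from its stabilization, and repeated stabilization makes all circles large.

Finally, suppose $\mathbf p^\ell\mapsto P^\ell$ is known for $Z\#T$. Compare $\mathbf p\,\mathbf p^\ell=\mathbf p^\ell\mathbf p$ with Lemma 3(c) and cancel $P^r$. This proves it for $Z$, and hence in every genus. Take adjoints for $\mathbf n^\ell$. ∎

## 5. Rigidity

Let $X$ and $X'$ be graded by sets $S$ and $S'$. Then $\operatorname{Hom}(X,X')$ is graded by the orbits of pairs $(\sigma,\sigma')\in S\times S'$ lying over the same idempotents, under the simultaneous groupoid actions. The element $\lambda$ acts on these degrees through $\sigma'$.

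Call the pair $(X,X')$ *peaked* if this Hom space lies in one free $\lambda$-orbit and is one-dimensional in its highest degree. The nonzero element in that degree is the *top class*. We also allow $\operatorname{Hom}=0$, with top class $0$. Graded isomorphisms preserve top classes. Whenever we call a map a top class, we are asserting that its pair is peaked.

**Lemma 8.**

(a) The identity of $\mathrm{Id}$ is a top class.

(b) If $f:X\to X'$ is a top class, then so are $\Phi_\tau f$, $f\Phi_\tau$, $Pf$ and $fN$. So are
$$f\otimes\theta:P_LX\to P_{L'}X',\qquad f\otimes1:X\to X'\otimes\Lambda,\qquad f\otimes\rho^*:X\otimes\Lambda\to X',$$
where $\rho^*$ takes the coefficient of $\rho$.

*Proof.* (a) The space $\operatorname{End}(\mathrm{Id})\cong\operatorname{End}(DD_Z)$ is finite-dimensional and graded by the conjugacy classes of $G(Z)$. Conjugating by products of arcslide bimodules shows that the image of its support in $H_1(F(Z))$ is invariant under $Sp(2g,\mathbb Z)$. Nonzero orbits of this group are infinite, so the support lies in $\lambda^{\mathbb Z}$.

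By (Q1) and (1), that part of the morphism complex of $DD_Z$ lies in degrees at most zero. Its degree-zero elements are the maps $x_s\mapsto k_sx_s$. Such a map is a cycle only if $k_s=k_t$ whenever a short chord joins $s$ to $t$. So $k_s$ is constant, by Lemma 1 or because there is only one $s$.

(b) The bimodules $\Phi_\tau$ are invertible and have principal grading sets, which settles the first two cases. Full faithfulness of induction gives a graded identification
$$\operatorname{Hom}(P_KX,P_{K'}X')=\operatorname{Hom}(X,X')\otimes\operatorname{Hom}(K,K').$$
Likewise $XN$ is induced, on the right, from the tensor product of $X$ with the dual of $L$. So $\operatorname{Hom}(XN,X'N)=\operatorname{Hom}(X,X')\otimes\Lambda$. The remaining claims follow from (2). ∎

A cobordism is *positive* if it is built from its incoming end using only 1-handles, and *negative* if it is built using only 2-handles. Mapping cylinders are both. A cobordism is *elementary* if it is a negative cobordism followed by a positive one.

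**Corollary 9 (rigidity).** The identity of the bimodule of an elementary cobordism is a top class. There is exactly one graded isomorphism between any two representatives of this bimodule.

*Proof.* The first claim follows from Lemma 8 and Proposition 7. Suppose the bimodule is nonzero. Since its identity is homogeneous, its grading set is a single orbit.

The degree of a graded automorphism is the graph of its bijection of the grading set. So that bijection is $\lambda^n$ for some $n\le0$. The same holds for the inverse, so $n=0$. The automorphism is therefore the top class, which is the identity. ∎

## 6. Naturality and gluing

Here we work with PL 3-manifolds, using the standard equivalence between smooth and PL manifolds and isotopy classes in dimension three. Near the side $S^1\times I$, all surfaces are horizontal, and homeomorphisms only reparametrize the height.

A *cut* of $Y$ is an embedding of some $F(Z)$ that divides $Y$ into two cobordisms. We count the two ends as cuts, called $0$ and $\infty$. Let $Y_a$ be the part of $Y$ below the cut $a$. If $b$ lies strictly above $a$, write $a<b$, and let $[a,b]$ be the cobordism between them.

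A *slicing* is a chain $\mathbf s=(0=a_0<\dots<a_n=\infty)$ whose consecutive pieces are elementary. Slicings exist; Heegaard splittings are examples. Fix a representative bimodule for each homeomorphism class of elementary cobordisms, and let $M_{\mathbf s}$ be the composite of the bimodules of the pieces.

If $\mathbf t$ refines $\mathbf s$, then Proposition 7 and Corollary 9, applied to each piece of $\mathbf s$, give a canonical *refinement isomorphism* $M_{\mathbf t}\to M_{\mathbf s}$. By Corollary 9 these are transitive.

**Lemma 10.** Given finitely many cuts, there is a cut $a'>a$ for each $a\ne\infty$ among them such that, with $\infty'=\infty$:

* $[a,a']$ is positive;
* if $a<b$, then $a'<b'$ and $[a',b']$ is negative.

*Proof.* Remove from $Y$ a collar of the side in which all the given cuts are horizontal, and a collar of the top missing all of them except $\infty$. Call the closure of the remainder $Y^\circ$. Triangulate $Y$ so that $Y^\circ$ and every $Y_a$ are subcomplexes. Let $\Gamma$ be the 1-skeleton of $Y^\circ$.

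Working from the top down, choose regular neighbourhoods $U_a$ of $Y_a\cup\Gamma$ with $U_a\subset\operatorname{int}U_b$ whenever $a<b$. Put $U_\infty=Y$. Let $a'$ be the frontier of $U_a$, with any parametrization.

The manifold $U_a$ is obtained from $Y_a$ by adding a collar, 0-handles and 1-handles. It is connected, so the 0-handles cancel. Hence $a'$ is connected and $[a,a']$ is positive.

Up to a collar, $U_b$ is obtained from $U_a$ by adding one handle for each 2-simplex and 3-simplex of $Y_b\cap Y^\circ$ not in $Y_a$. So $[a',b']$ is connected and has only 2- and 3-handles. Turning it upside down shows that the 3-handles cancel. ∎

**Proposition 11.** Any two slicings are joined by a zigzag of refinements, and all such zigzags induce the same isomorphism.

*Proof.* Take any finite family of slicings, and apply Lemma 10 to all their cuts. For $\mathbf s=(a_0<\dots<a_n)$ in the family and $0\le j<n$, put
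$$\mathbf s_j=(a_0<\dots<a_j<a_j'<\dots<a_{n-1}'<\infty),\qquad \mathbf s_n=\mathbf s.$$
These are slicings.

The piece $[a_{j-1},a_j']$ is an elementary cobordism followed by a positive one, so it is elementary. Hence $\mathbf s_j$ and $\mathbf s_{j-1}$ both refine a slicing that has this piece undivided. Also $\mathbf s_0$ refines $\mathbf h=(0<0'<\infty)$. We obtain a zigzag from $\mathbf s$ to $\mathbf h$, and so an isomorphism $k_{\mathbf s}:M_{\mathbf s}\to M_{\mathbf h}$. This proves the first claim.

Now let $\mathbf t$ be a member of the family that refines $\mathbf s$. Let $a<b$ be consecutive cuts of $\mathbf s$. The steps of $k_{\mathbf t}$ that pass from $b$ down to $a$ change only the factors belonging to $[a,b']$. Their composite is a graded isomorphism between two representatives of the bimodule of this elementary piece. By Corollary 9 it agrees, under the refinement isomorphisms, with the single corresponding step of $k_{\mathbf s}$.

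The final steps also agree, because $[0',\infty]$ is elementary. So $k_{\mathbf t}$ is the refinement isomorphism followed by $k_{\mathbf s}$.

Consequently every zigzag within the family from $\mathbf s$ to $\mathbf u$ induces $k_{\mathbf u}^{-1}k_{\mathbf s}$. Any two zigzags lie in a common finite family. ∎

**Proof of parts 1 and 2.** Define $M(Y)$ by the transitive system $(M_{\mathbf s})$.

A homeomorphism $h$ carries a slicing to a slicing with homeomorphic pieces, so $M_{h\mathbf s}=M_{\mathbf s}$. These identifications commute with refinement. They define $M(h)$, functorially in $h$.

Suppose $h$ is isotopic to the identity. By fragmentation [HZ], it is a product of homeomorphisms, each supported in a small ball away from the side or near one horizontal circle of the side. For each factor there is a slicing whose interior cuts miss its support. The factor fixes that slicing, and so acts as the identity.

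The gluing isomorphism is concatenation of slicings. It commutes with refinements and homeomorphisms, and it is associative. The unit is the unique graded isomorphism $M(F\times I)\cong\mathrm{Id}$. The unit axioms follow from Corollary 9, since adding a collar to an elementary piece leaves it elementary. ∎

## 7. Four-dimensional cobordisms

There are three *model surgeries*. In the first, the sphere lies in a product cobordism. In the second, it is the core of the solid torus summand of $\mathbf p$. In the third, it is the essential sphere of $\mathbf{np}=(F\times I)\#(S^1\times S^2)$. By Lemma 8, each has a top class.

| Sphere | Surgery | Top class |
|---|---|---|
| $S^0$ | $\mathrm{id}\rightsquigarrow\mathbf{np}$ | $\mathrm{id}\otimes1:\mathrm{Id}\to\mathrm{Id}\otimes\Lambda$ |
| $S^1$ | $\mathbf p\rightsquigarrow\mathbf p'$ | $\mathrm{id}\otimes\theta:P^r_L\to P^r_{L'}$ |
| $S^2$ | $\mathbf{np}\rightsquigarrow\mathrm{id}$ | $\mathrm{id}\otimes\rho^*:\mathrm{Id}\otimes\Lambda\to\mathrm{Id}$ |

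Let $\mathbb S\subset Y$ be a framed sphere with $Y(\mathbb S)$ connected, and let $a$ be a cut below it. A system of *tethers* consists of disjoint arcs above $a$ joining $\mathbb S$ to $a$. We take one arc from each point of a 0-sphere, one from a knot, or one from each side of a 2-sphere. Tethers always exist for $a=0$.

A *chart* based at $a$ is a piece $X=[a,b]$ that is a regular neighbourhood, above $a$, of the union of $a$, $\mathbb S$ and a system of tethers. After reparametrizing $b$, the pair $(X,\mathbb S)$ is a model surgery. So there is a top class $M(X)\to M(X(\mathbb S))$.

Tensor this class with the identities of the pieces below and above $X$, and apply the gluing isomorphisms. This gives a map
$$F_{\mathbb S}:M(Y)\to M(Y(\mathbb S)).$$

**Lemma 12.** $F_{\mathbb S}$ does not depend on the chart.

*Proof.* Suppose two charts lie in a common piece $X$, and each induces a top class $M(X)\to M(X(\mathbb S))$. Then they induce the same map on $M(X)$. By associativity of gluing, they induce the same map on $M(Y)$. We use this observation twice.

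*Charts at the same cut.* By Lemma 8(b), following a chart with a positive cobordism preserves the top class. In particular, shrinking a chart does not change $F_{\mathbb S}$.

Given two tether systems, general position provides a third disjoint from both. So we may assume the two are disjoint. Let $X$ be a regular neighbourhood of the union of $a$, $\mathbb S$ and both systems. For either system, $X$ is a thin chart for that system followed by a positive cobordism. So the two maps agree.

*Changing the cut.* The cobordism below any cut $a\neq0$ is a composite of single handles, if necessary including a cancelling pair. So it suffices to move the base of a chart $X$ down through a single-handle piece $C$ directly below it. By Corollary 9 and Lemma 8(b), the chart $X$ induces a top class on $X\circ C$. We find a chart at the bottom of $C$ that also does.

If $\mathbb S$ has dimension 0 or 2, move the ball or the $S^1\times S^2$ summand containing it down through $C$. The new chart induces $\mathrm{id}_{M(C)}\otimes1$ or $\mathrm{id}_{M(C)}\otimes\rho^*$. Both are top classes.

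If $\mathbb S$ is a knot, reparametrize so that $X=\mathbf p$ and $C$ is $\mathbf p^\ell$ or $\mathbf n^\ell$. Interchanging the two handles gives a chart at the bottom of $C$. By naturality in $K$ in Lemma 3(c), the map it induces differs from the one induced by $X$ by graded isomorphisms of source and target. So it is a top class.

Thus every chart gives the same map as a chart based at $0$. ∎

**Proof of part 3.** We check the relations of (Q5) with $n=3$. Relation (R1) is part 1. Relations (R2) and (R5) hold because charts and top classes are defined intrinsically.

For (R3), the complement of $\mathbb S\cup\mathbb S'$ is connected. So we can choose a chart $[0,a]$ for $\mathbb S$ that misses $\mathbb S'$, and then a chart $[a,b]$ for $\mathbb S'$. The two maps act on different tensor factors, so they commute.

For (R4), isotope the cancelling pair into standard position in a ball, and enclose the ball in a product piece. There are two cases.

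*A 1-handle and a 2-handle.* The piece changes as $\mathrm{id}\rightsquigarrow\mathbf{np}\rightsquigarrow\mathbf{np}'$. A twist about $c$ adjusts the framing without changing $\mathbf n$ or $\mathbf p$. By Lemma 3(a), the composite is $\mathrm{Id}$ tensored with
$$\mathbb F\to\operatorname{Hom}(L,L)\to\operatorname{Hom}(L,L'),\qquad 1\mapsto1\mapsto\theta.$$

*A 2-handle and a 3-handle.* The piece changes as $\mathbf{np}'\rightsquigarrow\mathbf{np}\rightsquigarrow\mathrm{id}$. The top class $P^r_{L'}\to P^r_L$ is $\mathrm{id}\otimes\theta'$. By (2), the composite is $\mathrm{Id}$ tensored with
$$\operatorname{Hom}(L,L')\to\operatorname{Hom}(L,L)\to\mathbb F,\qquad\theta\mapsto\rho\mapsto1.$$

In both cases the composite is a graded isomorphism between bimodules of product cobordisms. By Corollary 9 it equals the map induced by the cancellation diffeomorphism.

Hence $M(W)$ is well defined and respects stacking.

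A chart in $Y_1$ or $Y_2$ is also a chart in $Y_2\circ Y_1$. So the gluing isomorphism commutes with surgery maps in either factor, as well as with diffeomorphisms. These generate all 2-morphisms. Therefore gluing along $F(Z)\times I$ corresponds to the tensor product. ∎

## 8. Uniqueness and comparison

Part 4 has the following precise form.

**Proposition 13.** Let $M'$ be a pseudofunctor on $\mathrm{Cob}$ with $M'(Z)=A(Z,w)$. Assume that:

* its bimodules are graded, and its values on $\tau,\mathbf p,\mathbf n$ are graded isomorphic to $\Phi_\tau,P^r,N^r$;
* its gluing, unit and diffeomorphism maps are graded isomorphisms;
* its maps for the model surgeries are homogeneous.

Then there is a unique graded isomorphism of pseudofunctors $M'\to M$ that is the identity on algebras.

*Proof.* On an elementary cobordism, Corollary 9 gives a unique graded isomorphism. A slicing then gives an isomorphism $M'(Y)\to M(Y)$. By Corollary 9 it is unchanged by refinement, so by Proposition 11 it is independent of the slicing. It commutes with gluing and diffeomorphisms, and it is the only such family. It remains to compare the maps for the model surgeries.

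Write the maps of $M'$ for the three models as
$$u_0\otimes1+u_1\otimes\rho,\qquad z\otimes\theta,\qquad v_0\otimes1^*+v_1\otimes\rho^*,$$
with homogeneous coefficients in $\operatorname{End}(\mathrm{Id})$. By Lemma 8(a), this algebra vanishes in positive degrees and is $\mathbb F$ in degree zero.

The first cancellation relation gives $zu_0=1$, so $z=u_0=1$. The second then gives $v_1=1$. Homogeneity puts $u_1$ and $v_0$ in degree $1$, so they vanish. ∎

**Proof of part 5.** Only this comparison uses the analytic theory. In [LOT3], the bimodules of (Q1) and (Q2) are identified with $\widehat{CFDD}$ of the identity and of the arcslides. It is also shown there, in §8, that $\widehat{CFDD}$ of a standard single-handle cobordism is induced from $DD_Z$ tensored with the module of a solid torus.

For the 1-handle, this is $P\,DD_Z$ by definition. For the 2-handle, the mirror image of the argument in Lemma 3(c) shows that $N^\ell$ is $q_*$ followed by $R\mathrm{Hom}(L,-)$. By (Q3), $N^\ell DD_{T\#Z}$ is then the required induced bimodule.

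Arcslides, $\mathbf p$ and $\mathbf n^\ell$ generate all 1-morphisms. So the pairing theorem of [LOT2] gives $M(Y)\simeq\widehat{CFDA}(Y)$ in weight $w$. For a closed manifold with a ball removed and $w=0$, a Heegaard splitting gives $M(Y)=N^g\Phi P^g$. This is the complex computing $\widehat{HF}$ in [LOT3] and [Z1]. ∎

## References

* [Br] T. Brown, *Bordered Floer homology and Lefschetz fibrations with corners*, arXiv:1310.3446.
* [Co] J. Cohen, *Composition maps in Heegaard Floer homology*, preprint, 2023.
* [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.
* [GaK] D. Gay, R. Kirby, *Indefinite Morse 2-functions: broken fibrations and generalizations*, Geom. Topol. 19 (2015), 2465–2534.
* [GuK] G. Guth, S. Kang, *Invariant splitting principles for the Lipshitz–Ozsváth–Thurston correspondence*, arXiv:2404.06618.
* [HL] K. Hendricks, R. Lipshitz, *Involutive bordered Floer homology*, arXiv:1706.06557.
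* [HZ] J. Hudson, E. C. Zeeman, *On combinatorial isotopy*, Publ. Math. IHÉS 19 (1964).
* [JTZ] A. Juhász, D. Thurston, I. Zemke, *Naturality and mapping class groups in Heegaard Floer homology*, arXiv:1210.4996.
* [Ju] A. Juhász, *Defining and classifying TQFTs via surgery*, arXiv:1408.0668.
* [LMW] R. Lipshitz, C. Manolescu, J. Wang, *Combinatorial cobordism maps in hat Heegaard Floer theory*, arXiv:math/0611927.
* [LOT1] R. Lipshitz, P. Ozsváth, D. Thurston, *Bordered Heegaard Floer homology*, arXiv:0810.0687.
* [LOT2] R. Lipshitz, P. Ozsváth, D. Thurston, *Bimodules in bordered Heegaard Floer homology*, Geom. Topol. 19 (2015), 525–724.
* [LOT3] R. Lipshitz, P. Ozsváth, D. Thurston, *Computing $\widehat{HF}$ by factoring mapping classes*, Geom. Topol. 18 (2014), 2547–2681.
* [LOT4] R. Lipshitz, P. Ozsváth, D. Thurston, *A tour of bordered Floer theory*, arXiv:1107.5621.
* [OS] P. Ozsváth, Z. Szabó, *Holomorphic triangles and invariants for smooth four-manifolds*, arXiv:math/0110169.
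* [OSS] P. Ozsváth, A. Stipsicz, Z. Szabó, *Combinatorial Heegaard Floer homology and nice Heegaard diagrams*, Adv. Math. 231 (2012), 102–171.
* [We] K. Wehrheim, *Floer field philosophy*, 2016.
* [Z1] B. Zhan, *Combinatorial proofs in bordered Heegaard Floer homology*, arXiv:1405.3004.
* [Z2] B. Zhan, *Explicit Koszul-dualizing bimodules in bordered Heegaard Floer homology*, arXiv:1403.6215.
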